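\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hd}{\mathcal{H}^{d}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bo}{\bar\omega}
\newcommand{\ex}{\mathbf{e}}
\newcommand{\fl}{\mathbf{f}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\diver}{div}

\title[Anisotropic perimeters without ellipticity]{Regularity for anisotropic perimeters\\ without ellipticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Almost minimizers of the anisotropic perimeter
\[
E\mapsto\int_{\partial^*E\cap\Omega}\Phi(x,\nu_E)\dd\mathcal{H}^{n-1}
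\]
have Lipschitz boundary outside a closed set of dimension at most $n-2$ whenever the modulus of convexity $\omega$ of $\Phi$ satisfies $\int_0\log\log(1/\omega(t))\dd t<\infty$, and this condition is sharp. Neither ellipticity nor differentiability is assumed, so every $\ell^p$ norm with $1<p<\infty$ is covered. If moreover $n=3$ and $\Phi$ is $C^{1,1}$ in the normal variable, the whole boundary is $C^1$.
\end{abstract}

\maketitle

\section{Introduction}
This paper extends De Giorgi's flatness theorem for minimal boundaries to surface energies that are not elliptic, and determines how much convexity such an extension needs. We consider
\begin{equation}\label{functional}
E\mapsto\mathcal{P}(E,\Omega):=\int_{\partial^*E\cap\Omega}\Phi(x,\nu_E)\dd\mathcal{H}^{n-1},
\end{equation}
where $\Omega\subset\R^n$ is open, $n\ge3$, and $E$ is a set of locally finite perimeter, with reduced boundary $\partial^*E$ and outer normal $\nu_E$. A guiding example is
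\begin{equation}\label{model}
\Phi(x,\xi)=|\xi|_p+a(x)|\xi|+b(x)|\xi|_1,\qquad |\xi|_p:=\Big(\sum_{i=1}^n|\xi_i|^p\Big)^{1/p},
\end{equation}
with $1<p<\infty$ and bounded H\"older coefficients $a(\cdot),b(\cdot)\ge0$. The classical theory asks that the eigenvalues of $\partial_{\xi\xi}\Phi(x,\nu)$ on $\nu^\perp$ stay between two positive constants for $|\nu|=1$. For $p\ne2$ this fails already when $a\equiv b\equiv0$: as $\nu$ approaches any coordinate hyperplane, an eigenvalue vanishes if $p>2$ and blows up if $p<2$. Near such normals, linearization does not produce an elliptic equation from which a decay of the excess could be inherited.

We assume that $\xi\mapsto\Phi(x,\xi)$ is convex and positively one-homogeneous, and that
\begin{equation}\label{ass}
\begin{cases}
\ |\xi|\le\Phi(x,\xi)\le\Lambda|\xi|,\\
\ |\Phi(x,\xi)-\Phi(y,\xi)|\le\kappa|x-y|^\alpha|\xi|,\\
\ \Phi(x,\nu_1)+\Phi(x,\nu_2)-\Phi(x,\nu_1+\nu_2)\ge\omega(|\nu_1-\nu_2|)
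\end{cases}
\end{equation}
for all $x,y\in\Omega$, $\xi\in\R^n$ and all unit vectors $\nu_1\neq\nu_2$. Here $\Lambda\ge1$, $\kappa\ge0$, $\alpha\in(0,1]$, and $\omega\colon(0,2]\to(0,\infty)$ is nondecreasing. Elliptic integrands have $\omega(t)\approx t^2$. We only require
\begin{equation}\label{LL}
\int_0^1\log\log\Big(e+\frac1{\omega(t)}\Big)\dd t<\infty .
\end{equation}
This allows all powers, and even $\omega(t)=\exp(-\exp(t^{-s}))$ for $0<s<1$. Almost minimizers, see Definition \ref{defmin}, minimize \eqref{functional} in balls of radius $r$ up to an error $\kappa r^{n-1+\alpha}$. They include local minimizers, also in the presence of a bounded bulk term. Our central result says that flat almost minimizers are Lipschitz.

\begin{thm}\label{t1}
Let $E$ be an almost minimizer of \eqref{functional}, under assumptions \eqref{ass} and \eqref{LL}. For every $L\in(0,1/2]$ there is $\eps_*\equiv\eps_*(n,\Lambda,\alpha,\omega,L)>0$ with the following property. If $x_0\in\partial E$, $B_r(x_0)\Subset\Omega$, $|\nu|=1$ and
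\begin{equation}\label{flat}
r^{-n}\big|\big(E\triangle\{x:(x-x_0)\cdot\nu<0\}\big)\cap B_r(x_0)\big|+\kappa r^\alpha\le\eps_*,
\end{equation}
then $|\nu_E-\nu|\le L$ on $\partial^*E\cap B_{r/2}(x_0)$, and in $B_{r/4}(x_0)$ the set $E$ is the subgraph, in direction $\nu$, of an $L$-Lipschitz function.
\end{thm}

The singular set $\Sigma$ consists of those points of $\partial E\cap\Omega$ that have no neighbourhood in which $E$ is a Lipschitz subgraph in some direction. It is relatively closed. Our bound on its size improves with the exponent $\beta\in[0,1]$ in
\begin{equation}\label{smooth}
\Phi(x,\nu+\xi)+\Phi(x,\nu-\xi)-2\Phi(x,\nu)\le\Lambda'|\xi|^{1+\beta}\qquad\text{for }|\nu|=1,\ |\xi|\le1/2 .
\end{equation}
Inequality \eqref{smooth} always holds with $\beta=0$. It holds with $\beta>0$ if $\Phi(x,\cdot)$ is $C^{1,\beta}$ on the unit sphere, uniformly in $x$.

\begin{thm}\label{t2}
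Let $E$ be an almost minimizer of \eqref{functional}, under assumptions \eqref{ass}, \eqref{LL} and \eqref{smooth}. Then $\Sigma\cap\partial^*E=\emptyset$, the normal $\nu_E$ is continuous on $\partial^*E$, and
\begin{equation}\label{dim}
\dim_{\mathcal H}\Sigma\le\dim_{\mathcal H}(\partial E\setminus\partial^*E)\le n-2-\beta .
\end{equation}
If $n=3$ and $\beta=1$, then $\partial E\cap\Omega$ is a $C^1$ surface.
\end{thm}

Up to a constant factor, the integrand \eqref{model} satisfies \eqref{ass} with $\omega(t)\approx t^{\max\{2,p\}}$, by the uniform convexity of $\ell^p$. No relation between $p$ and the H\"older exponents of $a(\cdot)$, $b(\cdot)$ is needed. If $b\equiv0$ we can take $\beta=\min\{1,p-1\}$. In particular, boundaries minimizing the $\ell^p$ perimeter in $\R^3$ are $C^1$ for $2\le p<\infty$. The same is true for every norm that is real analytic away from the origin, since \L ojasiewicz's inequality then gives a modulus of power type.

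Condition \eqref{LL} cannot be weakened. In the next statement, note that multiplying $\omega(t)$ by $t^2$ has no effect on the convergence of the integral.

\begin{thm}\label{t3}
Let $\omega\colon(0,2]\to(0,1]$ be nondecreasing, and suppose that \eqref{LL} fails. Then there are a norm $\Phi$ on $\R^n$, satisfying \eqref{ass} with modulus $t^2\omega(t)$, and an almost minimizer $E$ of \eqref{functional} in $\R^n$, with $\alpha=1$, such that $\mathcal{H}^{n-1}(\Sigma)>0$.
\end{thm}

Nor can ``Lipschitz'' be replaced by ``$C^1$'' in Theorem \ref{t1} when $n\ge5$; see Remark \ref{cone}.

We now compare these statements with earlier work. For the area functional, regularity near flat points is due to De Giorgi \cite{DG}. Almgren \cite{Al} extended it to smooth elliptic integrands, and new proofs and versions for almost minimizers were given by Bombieri \cite{Bo}, Schoen \& Simon \cite{SS} and Duzaar \& Steffen \cite{DuS}. For minimizers of such integrands, Schoen \& Simon \& Almgren \cite{SSA} proved that $\mathcal H^{n-3}(\Sigma)=0$, and Morgan \cite{Mor} found a singular example in $\R^4$. Figalli \cite{Fi} lowered the smoothness of the integrand to $C^{1,1}$. All these results use two-sided bounds on the second derivatives of $\Phi$. Without such bounds one has density estimates and uniform rectifiability, see David \& Semmes \cite{DaS}. Finer information is available for curves, see Ambrosio \& Novaga \& Paolini \cite{ANP} and De Pauw \& Lemenant \& Millot \cite{DLM}. To our knowledge, it was open even for the $\ell^p$ perimeter in $\R^3$, $p\neq2$, whether a minimizing boundary is a graph near almost every point.

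More is known for degenerate nonparametric integrals $\int F(Dv)\dd x$. De Silva \& Savin \cite{DSS} and Colombo \& Figalli \cite{CF} prove continuity properties of $Dv$ under conditions on the set where $F$ degenerates, while Mooney \cite{Moo} shows that strict convexity does not imply $C^1$ regularity. Bousquet \& Brasco \& Leone \& Verde \cite{BBLV} obtain Lipschitz bounds for the orthotropic $p$-energy, and Koch \& Sch\"affner \cite{KS} obtain $L^q$ gradient bounds for equations lacking strong monotonicity.

Our method comes from nonuniformly elliptic Schauder theory. In their study of multi-phase integrals at nearly linear growth, F. De Filippis \& Piccinini \cite{DP}, building on C. De Filippis \& Mingione \cite{DM1,DM2}, face an equation that cannot be differentiated and for which perturbative decay estimates fail. They still bound the gradient by a De Giorgi iteration. The iteration rests on a Caccioppoli inequality of fractional order on the level sets of the gradient, whose constants may depend on an a priori Lipschitz bound, and on comparison with frozen problems. See \cite{DM3,DDH} for later developments. There the obstruction to differentiating lies in the variable $x$. Here it lies in the variable $\xi$, and we run the iteration on the level sets of $\nu_E$. Two points need new arguments.
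\begin{itemize}
\item Our fractional Caccioppoli inequality \eqref{cacc} uses only monotonicity and boundedness of the flux. Integrated over all step sizes, it gives a superlinear decay of level sets, at the price of a power of $\omega$ evaluated at the gap between two levels. The resulting decay is doubly exponential, and this explains \eqref{LL}. The same mechanism appears in Domar's proof \cite{Do} of Levinson's log-log theorem \cite{Le}.
\item The boundary is not known to be a graph, and the usual Lipschitz approximation has an energy error as large as the quantity we want to improve. We move this error into a thin annulus. Inside the annulus, the flux of the frozen problem serves as a calibration.
\end{itemize}
We do not know whether strict convexity alone suffices for exact minimizers, since Theorem \ref{t3} concerns almost minimizers. We also do not claim that \eqref{dim} is optimal.

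\subsubsection*{Organization of the paper} Section \ref{pre} fixes the notation and collects elementary facts on convexity and almost minimizers. Section \ref{frozen} contains the level set estimates for the frozen problem. Theorems \ref{t1}--\ref{t3} are proved in Section \ref{main}.

\section{Preliminaries}\label{pre}
\subsection{Notation}
We put $d:=n-1$ and write $x=(x',x_n)\in\R^d\times\R$ and $\Pi(x):=x'$. Open balls of $\R^n$ and $\R^d$ are $B_r(x)$ and $B'_r(x')$, the centre being omitted when it is the origin. For $z\in\R^d$, $m>0$, a unit vector $\nu$ and a function $w$ of $x'$, we set
\begin{gather*}
C_r:=B'_r\times(-1,1),\qquad H_\nu:=\{x:x\cdot\nu<0\},\qquad E_w:=\{x:x_n<w(x')\},\\
|z|_\infty:=\max_i|z_i|,\qquad N(z):=\frac{(-z,1)}{\sqrt{1+|z|^2}},\qquad K_m:=\{\xi\in\R^n:|\xi'|_\infty\le m\xi_n\}.
\end{gather*}
Thus $N(z)\in K_m$ if and only if $|z|_\infty\le m$. By $\phi_\tau$ we denote a standard even mollifier supported in $B'_\tau$. Unless stated otherwise, constants $c\ge1$ depend only on $n,\Lambda,\alpha,\omega$, and may change from line to line.

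We use the basic theory of sets of finite perimeter as in \cite{AFP,Ma}, and write $P(E,U):=\Hd(\partial^*E\cap U)$. Boundaries are taken relative to $\Omega$. We always choose a representative of $E$ for which $\partial E$ is the support of $D\one_E=-\nu_E\,\Hd|_{\partial^*E}$.

\begin{definition}\label{defmin}
A set $E$ of locally finite perimeter in $\Omega$ is an almost minimizer of \eqref{functional} if
\[
\mathcal P(E,B_r(x))\le\mathcal P(F,B_r(x))+\kappa r^{d+\alpha}
\]
for every set $F$ of locally finite perimeter with $E\triangle F\Subset B_r(x)\Subset\Omega$.
\end{definition}

Our assumptions are invariant under rigid motions, and passing from $E$ to $(E-x_0)/r$ replaces $\kappa$ by $\kappa r^\alpha$. We measure the level sets of the normal, and the flatness of $E$, by
\begin{align*}
\ex(x,r,m)&:=r^{-d}\,\Hd\big(\{y\in\partial^*E\cap B_r(x):\nu_E(y)\notin K_m\}\big),\\
\fl(x,r)&:=\min_{|\nu|=1}r^{-n}\big|(E\triangle(x+H_\nu))\cap B_r(x)\big|.
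\end{align*}
A \emph{frozen integrand} $\Psi$ is an integrand as in \eqref{ass} that does not depend on $x$. We denote the corresponding perimeter by $P_\Psi$, and for a ball $B$ we let
\[
\dev_\Psi(E,B):=P_\Psi(E,B)-\inf\{P_\Psi(F,B):F\triangle E\Subset B\}.
\]

\subsection{Auxiliary results}
Let $\Psi$ be a frozen integrand, let $\nu_1\ne\nu_2$ be unit vectors, and let $Z$ belong to the subdifferential $\partial\Psi(\nu_2)$. Then $Z\cdot\xi\le\Psi(\xi)$ for all $\xi$, with equality at $\nu_2$. In particular $|Z|\le\Lambda$. Taking $\xi=\nu_1+\nu_2$ we find
\begin{equation}\label{conv1}
\Psi(\nu_1)-Z\cdot\nu_1\ge\omega(|\nu_1-\nu_2|).
\end{equation}
For $\delta\in(0,1]$ define
\[
\bo(\delta):=\min\big\{\delta^2,\ \omega\big(\delta/(17\Lambda^2)\big)\big\}.
\]
This function is nondecreasing and satisfies \eqref{LL} if $\omega$ does. We have
\[
|N(z_1)-N(z_2)|\ge|N(z_1)\wedge N(z_2)|\ge\frac{|z_1-z_2|}{\sqrt{1+|z_1|^2}\sqrt{1+|z_2|^2}}.
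\]
Hence, if $|z_1|,|z_2|\le4\Lambda$, $|z_1-z_2|\ge\delta$ and $Z\in\partial\Psi(N(z_2))$, then
\begin{equation}\label{conv2}
\Psi(N(z_1))-Z\cdot N(z_1)\ge\bo(\delta).
\end{equation}
Condition \eqref{LL} enters only through the next lemma.

\begin{lem}\label{gaps}
Assume \eqref{LL}, and let $a>0$, $\chi>1$, $\ell\in(0,1]$. There are positive numbers $\delta_j$ with $\sum_{j\ge0}\delta_j\le\ell$, and $\hat\eps\equiv\hat\eps(\Lambda,\omega,a,\chi,\ell)\in(0,1)$, such that $\bo(\delta_j)\ge\eps^{a\chi^j}$ for all $j\ge0$ and $\eps\in(0,\hat\eps]$.
\end{lem}
\begin{proof}
The function $\mathcal L(t):=\log\log(e+1/\bo(t))$ is nonincreasing and integrable on $(0,1)$. So $\mu(s):=|\{t\in(0,1):\mathcal L(t)>s\}|$ is integrable on $(0,\infty)$. Put $s_j:=\log(a\log(1/\hat\eps))+j\log\chi$. If $\hat\eps$ is small, then
\[
\sum_{j\ge0}\mu(s_j)\le\frac1{\log\chi}\int_{s_0-\log\chi}^\infty\mu(s)\dd s\le\frac\ell2 .
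\]
Let $\delta_j:=\mu(s_j)+2^{-j-2}\ell$. Since $\delta_j>\mu(s_j)$, we have $\mathcal L(\delta_j)\le s_j$. This gives $\bo(\delta_j)\ge\hat\eps^{\,a\chi^j}$.
\end{proof}

Let $U\Subset B$ be a ball or a cylinder with $P(E,\partial U)=0$, and let $F$ have finite perimeter in $U$. Using $(F\cap U)\cup(E\setminus U)$ as a competitor, we get
\begin{equation}\label{paste}
P_\Psi(E,U)\le P_\Psi(F,U)+\Lambda\int_{\partial U}|\one_E-\one_F|\dd\Hd+\dev_\Psi(E,B),
\end{equation}
where boundary values are meant as traces.

\begin{lem}\label{closure}
Let $\Psi_k\to\Psi$ locally uniformly be frozen integrands, and let $F_k\to F$ in $L^1(B)$ with $\sup_kP(F_k,B)<\infty$. If $\dev_{\Psi_k}(F_k,B)\to0$, then $\dev_\Psi(F,B)=0$.
\end{lem}
\begin{proof}
Let $G\triangle F\Subset B$. Almost every concentric ball $U$ with $G\triangle F\Subset U\Subset B$ satisfies $P(F_k,\partial U)=0$ and, along a subsequence, $\int_{\partial U}|\one_{F_k}-\one_G|\dd\Hd\to0$. Now \eqref{paste} and lower semicontinuity yield $P_\Psi(F,U)\le P_\Psi(G,U)$.
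\end{proof}

\subsubsection{Density and height bounds}
The following two lemmas are of a standard type, compare \cite{ANP,Ma}, and do not use strict convexity. In both, $E$ is an almost minimizer.

\begin{lem}\label{density}
There is $\kappa_*\equiv\kappa_*(n,\Lambda,\alpha)\in(0,1)$ such that, if $x\in\partial E$, $B_r(x)\Subset\Omega$ and $\kappa r^\alpha\le\kappa_*$, then
\begin{gather}
r^d/c\le P(E,B_r(x))\le cr^d,\qquad\min\{|B_r(x)\cap E|,|B_r(x)\setminus E|\}\ge r^n/c,\label{dens}\\
\dev_{\Phi(x,\cdot)}(E,B_r(x))\le c\kappa r^{d+\alpha}.\label{freeze}
\end{gather}
Moreover, $\Hd(\partial E\setminus\partial^*E)=0$.
\end{lem}
Balls as in this lemma will be called \emph{admissible}.
\begin{proof}
Let $B_r(x)\Subset\Omega$ be any ball. Comparing $E$ with $E\setminus B_\rho(x)$ gives
\[
P(E,B_\rho(x))\le\Lambda\Hd(E\cap\partial B_\rho(x))+\kappa r^{d+\alpha}\qquad\text{for a.e. }\rho<r.
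\]
This proves the upper bound in \eqref{dens}. Set $\mu(x,r):=r^{-n}|E\cap B_r(x)|+\kappa r^\alpha$, and choose $\rho\in(r/2,r)$ with $\Hd(E\cap\partial B_\rho(x))\le2\mu(x,r)r^d$. The isoperimetric inequality for $E\cap B_\rho(x)$ yields
\[
\mu(x,r/2)\le c\mu(x,r)^{n/d}+2^{-\alpha}\mu(x,r).
\]
Thus $E$ has density zero at $x$ if $\mu(x,r)\le\mu_*$, for some $\mu_*\equiv\mu_*(n,\Lambda,\alpha)\in(0,1)$. If $\mu(x,r)\le2^{-n}\mu_*$, this applies at every point of $B_{r/2}(x)$, so $x\notin\partial E$. The same argument works for the complement of $E$, and the volume bounds follow with $\kappa_*:=2^{-n-1}\mu_*$. The relative isoperimetric inequality gives the lower perimeter bound. The latter implies $\Hd|_{\partial E}\le c|D\one_E|$, hence the last assertion. For \eqref{freeze} we need only consider competitors with perimeter at most $cr^d$ in $B_r(x)$. For these, and for $E$, freezing $\Phi$ at $x$ changes the energy by at most $c\kappa r^{d+\alpha}$.
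\end{proof}

\begin{lem}\label{height}
There is $m_*\equiv m_*(n,\Lambda,\alpha)\in(0,1/(3d)]$ such that the following holds. If $B_r(x)$ is admissible, $0<m\le m_*$ and $\ex(x,r,m)\le m_*$, then
\[
B_{r/2}(x)\cap\{y_n<x_n-r/128\}\subset E,\qquad B_{r/2}(x)\cap\{y_n>x_n+r/128\}\cap E=\emptyset .
\]
\end{lem}
\begin{proof}
Otherwise, after rescaling, there are counterexamples $E_k$ in $B_1$ with $m_*=1/k$. By \eqref{dens}, a subsequence converges in $L^1(B_1)$ to a set $E_\infty$. The integrals of $|\nu_{E_k}'|$ and of the negative part of $\nu_{E_k}\cdot e_n$ over $\partial^*E_k\cap B_1$ tend to zero. So $E_\infty=\{y_n<t\}$ in $B_1$, for some $t\in[-1,1]$. By the volume bounds in \eqref{dens}, every limit of points of $\partial E_k\cap B_{1/2}$ lies on $\{y_n=t\}$. In particular $t=0$. For large $k$ the two caps in the statement therefore miss $\partial E_k$. They are connected, so $L^1$ convergence places the lower one inside $E_k$ and the upper one outside. This is a contradiction.
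\end{proof}

\section{Level set estimates for the frozen problem}\label{frozen}
Here we study graphs. We modify the nonparametric form of a frozen integrand for large slopes, which gives a rough Lipschitz bound. We then turn that bound into precise information on the level sets of the gradient.

Fix a frozen integrand $\Psi$, and for $z\in\R^d$ define
\[
f(z):=\Psi(-z,1),\qquad g(z):=\max\{f(z),|z|^2\}.
\]
Then $g=f$ in a neighbourhood of $\{|z|\le1\}$, and $g(z)=|z|^2$ for $|z|\ge2\Lambda$. Moreover,
\begin{equation}\label{lift}
\sigma\in\partial f(z)\quad\Longrightarrow\quad Z:=(-\sigma,f(z)-\sigma\cdot z)\in\partial\Psi(N(z)).
\end{equation}
Indeed, $\Psi(-z_1,1)-Z\cdot(-z_1,1)=f(z_1)-f(z)-\sigma\cdot(z_1-z)$ for all $z_1$. So the convex function $\xi\mapsto\Psi(\xi)-Z\cdot\xi$ has a local, hence global, minimum at $N(z)$. This identity and \eqref{conv1} show that $f$, and therefore $g$, is strictly convex. We also have
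\begin{equation}\label{conv3}
g(z_1)-g(z_2)-\sigma\cdot(z_1-z_2)\ge\bo(\delta)
\end{equation}
whenever $|z_1|,|z_2|\le4\Lambda$, $|z_1-z_2|\ge\delta$ and $\sigma\in\partial g(z_2)$. In fact, the analogous inequality holds for $f$ by \eqref{conv2}, and for $|z|^2$ because $\bo(\delta)\le\delta^2$. It passes to $g$, since $\sigma$ is a convex combination of subgradients of those of the two functions that equal $g$ at $z_2$.

We call $(v,\sigma)\in W^{1,2}(B')\times L^2(B',\R^d)$ a \emph{solution} in a ball $B'\subset\R^d$ if
\begin{equation}\label{EL}
\diver\sigma=0\quad\text{in }B',\qquad\sigma\in\partial g(Dv)\quad\text{a.e. in }B'.
\end{equation}
The rough bound exploits ellipticity at infinity, an idea of Chipot \& Evans \cite{CE}.

\begin{lem}\label{dirichlet}
For every Lipschitz function $u$ on $B'$ there is a solution $(v,\sigma)$ with $v\in u+W^{1,2}_0(B')$ and $\|v\|_{L^\infty}\le\|u\|_{L^\infty}$. For every ball $B'_t(y)\subset B'$ it satisfies
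\begin{equation}\label{rough}
\|Dv\|_{L^\infty(B'_{t/2}(y))}\le3\Lambda+\frac c{t^d}\int_{B'_t(y)}(|Dv|-3\Lambda)_+\dd x' .
\end{equation}
\end{lem}
\begin{proof}
Let $v$ minimize $\int_{B'}g(Dv)\dd x'$ in $u+W^{1,2}_0(B')$. The integral functional defined by $g$ is convex and continuous on $L^2$, so subdifferential calculus \cite{ET} provides $\sigma$ as in \eqref{EL}. Take $\sigma_0\in\partial g(0)$ and test $\diver(\sigma-\sigma_0)=0$ with $(v-\sup u)_+$ and $(\inf u-v)_+$. Strict monotonicity of $\partial g$ gives $\inf u\le v\le\sup u$.

For $\tau\in(0,1)$, let $v_\tau$ be the minimizer, in the same class, for $g_\tau(z):=g*\phi_\tau(z)+\tau|z|^2$. This integrand is smooth, with bounded and uniformly positive Hessian, so $v_\tau$ is smooth in $B'$ by the De Giorgi--Nash theorem. For $|z|\ge3\Lambda$, the function $g_\tau(z)-(1+\tau)|z|^2$ is constant. Hence, for any unit vector $e$, the function $v_\tau$ is harmonic in $\{D_ev_\tau>3\Lambda\}$, and $(D_ev_\tau-3\Lambda)_+$ is subharmonic in $B'$.

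Since $g\le g_\tau\le g+c\tau(1+|z|^2)$, the family $Dv_\tau$ is bounded in $L^2$, and
\[
\int_{B'}\big[g(Dv_\tau)-g(Dv)-\sigma\cdot(Dv_\tau-Dv)\big]\dd x'=\int_{B'}\big[g(Dv_\tau)-g(Dv)\big]\dd x'\to0 .
\]
By strict convexity, a subsequence of $Dv_\tau$ converges to $Dv$ a.e., and thus in $L^1$. So $(D_ev-3\Lambda)_+$ is subharmonic for every $e$, and the mean value inequality gives \eqref{rough}.
\end{proof}

\begin{thm}\label{levels}
Let $(v,\sigma)$ be a solution in $B'_R$ with $|Dv|\le4\Lambda$. Fix a unit vector $e\in\R^d$, and set $A(k,r):=|\{D_ev>k\}\cap B'_r|$. Then, for $k\ge0$, $\delta\in(0,1]$ and $0<r_1<r_2\le R$,
\begin{equation}\label{step}
A(k+3\delta,r_1)\le\frac{c}{\bo(\delta)^3(r_2-r_1)}\,A(k,r_2)^{1+1/d}.
\end{equation}
If \eqref{LL} holds, then for every $\ell\in(0,1]$ there is $\tilde\eps\equiv\tilde\eps(n,\Lambda,\omega,\ell)>0$ such that
\begin{equation}\label{sup}
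A(k,R)\le\tilde\eps R^d\quad\Longrightarrow\quad D_ev\le k+\ell\ \text{ a.e. in }B'_{R/2}.
\end{equation}
\end{thm}
\begin{proof}
In this proof $x$ denotes a point of $\R^d$. Put $\varrho:=(r_2-r_1)/2$ and $A:=A(k,r_2)$. We may assume $A>0$. For $0<h<\varrho$ and $x\in B'_{r_1+\varrho}$, write
\[
\tau_hv(x):=v(x+he)-v(x),\qquad w_h:=\tau_hv/h .
\]
Since $w_h$ is an average of translates of $D_ev$, Jensen's inequality gives
\begin{equation}\label{jensen}
\int_{B'_{r_1+\varrho}}(w_h-k)_+\dd x\le\int_{B'_{r_2}}(D_ev-k)_+\dd x\le4\Lambda A .
\end{equation}
Choose $\eta\in C^1_c(B'_{r_1+\varrho})$ with $0\le\eta\le1$, $\eta=1$ on $B'_{r_1}$ and $|D\eta|\le2/\varrho$. Testing $\diver\tau_h\sigma=0$ with $h\eta(w_h-k)_+$, we obtain
\[
\int_{\{w_h>k\}}\eta\,\tau_h\sigma\cdot\tau_hDv\dd x=-h\int(w_h-k)_+\,\tau_h\sigma\cdot D\eta\dd x .
\]
We have $|\sigma|\le8\Lambda$ and $\tau_h\sigma\cdot\tau_hDv\ge0$. By \eqref{conv3}, the latter product is at least $\bo(\delta)$ where $|\tau_hDv|\ge\delta$. This proves the fractional Caccioppoli inequality
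\begin{equation}\label{cacc}
\bo(\delta)\,\big|\{x\in B'_{r_1}:w_h(x)>k,\ |\tau_hD_ev(x)|\ge\delta\}\big|\le\frac{ch}{\varrho}A .
\end{equation}

Next we bound $w_h$ for large steps. The function $w_h$ is $8\Lambda/h$-Lipschitz. If $w_h(x)>k+\delta$ at some $x\in B'_{r_1}$, then $w_h>k+\delta/2$ on the ball of radius $\delta h/(16\Lambda)$ about $x$, and \eqref{jensen} forces $\delta^{d+1}h^d\le cA$. Let $h_0:=c_0\delta^{-2}A^{1/d}$, with $c_0\equiv c_0(n,\Lambda)$ large. If $h_0\ge\varrho$, then $A(k+3\delta,r_1)\le A\le h_0A/\varrho$, and \eqref{step} holds. So we assume $h_0<\varrho$, and then
\[
w_{h_0}\le k+\delta\qquad\text{in }B'_{r_1}.
\]

Let $x\in B'_{r_1}$ be a point where $D_ev(x)$ exists and exceeds $k+3\delta$. The function $\psi(h):=w_h(x)$ is locally Lipschitz on $(0,h_0]$, and
\[
\psi(0+)>k+3\delta,\qquad\psi(h_0)\le k+\delta,\qquad h\psi'(h)=D_ev(x+he)-\psi(h)\quad\text{a.e.}
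\]
In particular $|\psi'(h)|\le8\Lambda/h$. Let $T(x)$ be the set of $h\in(0,h_0)$ such that $k+\delta<\psi(h)<k+2\delta$ and $\psi'(h)<0$. Since $\psi$ descends through the whole interval $(k+\delta,k+2\delta)$,
\[
\delta\le\int_{T(x)}|\psi'(h)|\dd h\le8\Lambda\int_{T(x)}\frac{{\rm d}h}h .
\]
For $h\in T(x)$ we have $w_h(x)>k$ and $D_ev(x+he)<k+2\delta<D_ev(x)-\delta$. So $x$ belongs to the set in \eqref{cacc}. We integrate \eqref{cacc} over $(0,h_0)$ against ${\rm d}h/h$, and Fubini's theorem gives
\[
\frac{\delta\,\bo(\delta)}{8\Lambda}A(k+3\delta,r_1)\le\frac{ch_0}{\varrho}A .
\]
Since $\delta^3\ge\bo(\delta)^2$, this is \eqref{step}.

To prove \eqref{sup}, rescale to $R=1$. Apply Lemma \ref{gaps} with $a=1/(12d)$, $\chi=1+1/(2d)$, and $\ell/3$ in place of $\ell$. Set $k_j:=k+3\sum_{i<j}\delta_i$ and $A_j:=A(k_j,1/2+2^{-j-1})$. If $\tilde\eps\le\hat\eps$ and $A_j\le\tilde\eps^{\,\chi^j}$, then \eqref{step} yields
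\[
A_{j+1}\le c\,2^j\,\tilde\eps^{\,\chi^j/(4d)}\,\tilde\eps^{\,\chi^{j+1}}.
\]
For small $\tilde\eps$ we have $c2^j\tilde\eps^{\,\chi^j/(4d)}\le1$ for all $j$. By induction $A_j\to0$, and $k_j\le k+\ell$ gives \eqref{sup}.
\end{proof}

\section{Main Theorems}\label{main}
We first transfer the decay \eqref{step} from the gradient of a frozen solution to the normal of an almost minimizer. Iteration then gives Theorem \ref{t1}. Afterwards we estimate the set of points where $E$ is not flat, and construct the counterexample.

\subsection*{Proof of Theorem \ref{t1}} The argument has eight steps.

\medskip\noindent
{\it Step 1: The decay estimate.} We claim that there is $\bar\eps\equiv\bar\eps(n,\Lambda,\alpha,\omega)\in(0,\kappa_*)$ with the following property. Suppose that $x\in\partial E$, $B_r(x)\Subset\Omega$, $0<m\le m_*$, $0<\eps\le\bar\eps$, and
\begin{equation}\label{hyp}
\ex(x,r,m)\le\eps,\qquad\kappa r^\alpha\le\eps^2 .
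\end{equation}
Then, for every $\delta\in(0,1]$,
\begin{equation}\label{decay}
\ex(x,r/32,m+5\delta)\le c\,\bo(\delta)^{-5}\eps^{1+\gamma},\qquad\gamma:=\frac1{2d}.
\end{equation}
The claim is proved in Steps 2--6, during which $\bar\eps$ is reduced finitely many times. We rescale so that $x=0$ and $r=32$, and we set
\[
\Psi:=\Phi(0,\cdot),\qquad s:=\eps^\gamma,\qquad\Gamma:=\partial E\cap C_4 .
\]
We may assume $s<1/6$. Note that $\eps\le s$, $s^2=\eps^{1/d}$ and $s^d=\sqrt\eps$. By Lemma \ref{height}, within $B_{16}$ the set $E$ contains $\{x_n<-1/4\}$ and misses $\{x_n>1/4\}$.

\medskip\noindent
{\it Step 2: Lipschitz approximation.} We adapt the usual maximal function construction, see \cite{SS,Ma}. Let
\[
G:=\{x\in\Gamma:\ex(x,t,m)\le m_*\text{ for all }t\in(0,27]\}.
\]
This set is relatively closed in $\Gamma$. For each $x\in\Gamma\setminus G$ there is a ball $B_t(x)\subset B_{32}$ with $\ex(x,t,m)>m_*$, and \eqref{hyp} forces $t\le1$ if $\bar\eps$ is small. Vitali's covering lemma and Lemma \ref{density} give $\Hd(\Gamma\setminus G)\le c\eps$. Every vertical segment of $C_4$ meets $\Gamma$. Therefore
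\begin{equation}\label{bad}
|\mathcal B|\le c\eps,\qquad\text{where }\mathcal B:=B'_4\setminus\Pi(G).
\end{equation}
Lemma \ref{height}, applied at $x\in G$ with radius $3|x-y|$, shows that
\begin{equation}\label{coneprop}
|x_n-y_n|\le|x'-y'|\qquad\text{for all }x\in G,\ y\in\Gamma .
\end{equation}
Hence $G$ lies on the graph of a $1$-Lipschitz function $u\colon\R^d\to[-1/4,1/4]$.

By \eqref{coneprop}, the vertical segment through a point of $G$ contains no other point of $\Gamma$, so $E$ and $E_u$ agree a.e. on it. By \eqref{bad}, every point of $B'_4$ is within distance $cs^2$ of $\Pi(G)$. Thus \eqref{coneprop} gives $|y_n-u(y')|\le cs^2$ for all $y\in\Gamma$. On each vertical segment, $E$ and $E_u$ then differ in a set of length at most $cs^2$, and so
\begin{equation}\label{vol}
|(E\triangle E_u)\cap C_4|\le cs^2|\mathcal B|\le cs^2\eps .
\end{equation}

By locality of approximate tangent planes, $\nu_E(x)=\pm N(Du(x'))$ for $\Hd$-a.e. $x\in G$. The sign is positive, because by \eqref{coneprop} the cone $\{y_n-x_n<-|y'-x'|\}\cap C_4$ is contained in $E$. With \eqref{hyp} and \eqref{bad}, this gives
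\begin{equation}\label{levu}
|\{|Du|_\infty>m\}\cap B'_4|\le c\eps .
\end{equation}
Since $g(Du)=f(Du)\le2\Lambda$, the area formula also gives
\begin{equation}\label{enu}
\int_{B'_4}\varphi\,g(Du)\dd x'\le\int_\Gamma\varphi(x')\Psi(\nu_E)\dd\Hd+2\Lambda\int_{\mathcal B}\varphi\dd x'
\end{equation}
for every Borel function $\varphi\colon B'_4\to[0,1]$. Finally, $\one_E-\one_{E_u}$ vanishes in $C_4\cap\{|x_n|>1/4\}$. So for $X\in C^1_c(B'_4,\R^n)$, viewed as a field independent of $x_n$, the Gauss--Green formula reads
\begin{equation}\label{GG}
\int_\Gamma X\cdot\nu_E\dd\Hd-\int_{B'_4}X\cdot(-Du,1)\dd x'=\int_{C_4}(\one_E-\one_{E_u})\diver X\dd x .
\end{equation}

\medskip\noindent
{\it Step 3: Comparison with the frozen problem.} By \eqref{bad}, \eqref{vol} and Fubini's theorem, there is $\rho\in(3,4)$ such that $\Hd(\partial E\cap\partial C_\rho)=0$ and
\begin{equation}\label{rho}
\int_{\partial C_\rho}|\one_E-\one_{E_u}|\dd\Hd\le cs^2\eps,\qquad|\mathcal B\cap(B'_\rho\setminus B'_{\rho-3s})|\le cs\eps .
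\end{equation}
Let $(v,\sigma)$ be the solution in $B'_\rho$ with boundary datum $u$ given by Lemma \ref{dirichlet}. Since $|v|\le1/4$, the sets $E_v$ and $E_u$ have the same trace on $\partial C_\rho$, and $P_\Psi(E_v,C_\rho)=\int_{B'_\rho}f(Dv)\dd x'$. From \eqref{paste}, \eqref{freeze}, \eqref{hyp} and $f\le g$ we deduce
\begin{equation}\label{comp}
P_\Psi(E,C_\rho)\le\int_{B'_\rho}g(Dv)\dd x'+cs\eps .
\end{equation}
Set $\mathcal G:=g(Du)-g(Dv)-\sigma\cdot(Du-Dv)\ge0$. Using \eqref{EL}, then \eqref{enu} with $\varphi=\one_{B'_\rho}$, and then \eqref{bad} and \eqref{comp}, we find
\begin{equation}\label{breg}
\int_{B'_\rho}\mathcal G\dd x'=\int_{B'_\rho}[g(Du)-g(Dv)]\dd x'\le c\eps .
\end{equation}

\medskip\noindent
{\it Step 4: Bounds on $Dv$.} Where $|Dv|>3\Lambda$ we have $\sigma=2Dv$, and so $\mathcal G\ge|Dv|^2-2|Dv|\ge|Dv|$. We apply \eqref{rough} on the balls $B'_s(y)$ with $y\in B'_{\rho-s}$. For small $\bar\eps$, \eqref{breg} gives
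\[
|Dv|\le3\Lambda+c\eps s^{-d}=3\Lambda+c\sqrt\eps\le4\Lambda\qquad\text{a.e. in }B'_{\rho-s/2}.
\]
Now \eqref{conv3}, \eqref{breg} and \eqref{levu} imply that, for every $t\in(0,1]$,
\begin{equation}\label{levv}
|\{|Dv|_\infty>m+t\}\cap B'_{\rho-s/2}|\le\frac{c\eps}{\bo(t)} .
\end{equation}
We use Theorem \ref{levels} twice, each time in the directions $\pm e_1,\dots,\pm e_d$.

First take $t=1/(3d)$, so that $m+t\le2/(3d)$ and the right-hand side of \eqref{levv} is at most $c\sqrt\eps\,s^d$. For small $\bar\eps$ we can apply \eqref{sup} on each ball $B'_{s/2}(y)$, $y\in B'_{\rho-s}$, with $k=2/(3d)$ and $\ell=1/(3d)$. We obtain $|Dv|_\infty\le1/d$ near $y$, hence
\begin{equation}\label{one}
|Dv|\le1\qquad\text{a.e. in }B'_{\rho-s}.
\end{equation}
Next take $t=\delta$, and apply \eqref{step} with $k=m+\delta$, $r_1=2$ and $r_2=5/2$. This gives
\begin{equation}\label{V}
|V|\le c\,\bo(\delta)^{-5}s\eps,\qquad\text{where }V:=\{|Dv|_\infty>m+4\delta\}\cap B'_2 .
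\end{equation}

\medskip\noindent
{\it Step 5: The calibration.} Estimate \eqref{breg} is only linear in $\eps$. We now gain a factor $s$ by comparing $v$ directly with $E$. On $B'_\rho$ define
\[
Z:=(-\sigma,\ g(Dv)-\sigma\cdot Dv).
\]
By \eqref{EL},
\begin{equation}\label{Z}
Z\cdot(-Du,1)\le g(Du),\qquad\int_{B'_\rho}Z\cdot(-Du,1)\dd x'=\int_{B'_\rho}g(Dv)\dd x'.
\end{equation}
By \eqref{one} and \eqref{lift}, a.e. in $B'_{\rho-s}$ we have $Z\in\partial\Psi(N(Dv))$, and in particular $|Z|\le\Lambda$.

Choose $\eta\in C^1_c(B'_{\rho-2s})$ with $0\le\eta\le1$, $\eta=1$ on $B'_{\rho-3s}$ and $|D\eta|\le2/s$. We combine \eqref{comp} with \eqref{enu} for $\varphi=(1-\eta)\one_{B'_\rho}$. This $\varphi$ vanishes outside the thin annulus in \eqref{rho}. Using \eqref{Z} in the second line, we get
\begin{equation}\label{cal1}
\begin{split}
\int_\Gamma\eta\,\Psi(\nu_E)\dd\Hd&\le\int_{B'_\rho}g(Dv)\dd x'-\int_{B'_\rho}(1-\eta)g(Du)\dd x'+cs\eps\\
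&\le\int_{B'_\rho}\eta\,Z\cdot(-Du,1)\dd x'+cs\eps .
\end{split}
\end{equation}
Let $Z_\tau:=Z*\phi_\tau$ on $B'_{\rho-2s}$, with $\tau\in(0,s)$ so small that $\int\eta|Z-Z_\tau|\dd x'\le s\eps$. As a field independent of $x_n$, $Z_\tau$ is divergence free, and $|Z_\tau|\le\Lambda$. Thus $|\diver(\eta Z_\tau)|\le2\Lambda/s$. By \eqref{vol}, the right-hand side of \eqref{GG} with $X=\eta Z_\tau$ is at most $cs\eps$ in absolute value. Therefore \eqref{cal1} becomes
\begin{equation}\label{cal2}
\int_\Gamma\eta\,\mathcal D\dd\Hd\le cs\eps,\qquad\mathcal D:=\Psi(\nu_E)-Z_\tau\cdot\nu_E .
\end{equation}

\medskip\noindent
{\it Step 6: Proof of \eqref{decay}.} For $x\in\partial^*E\cap C_{\rho-2s}$ we have
\begin{equation}\label{D}
\mathcal D(x)=\int\phi_\tau(x'-y')\big[\Psi(\nu_E(x))-Z(y')\cdot\nu_E(x)\big]\dd y',
\end{equation}
and the bracket is nonnegative. Recall that $\eta=1$ on $B'_{5/2}$. We split $\partial^*E\cap C_{5/2}$ into the steep part $\Gamma_0$, where $\nu_E\cdot e_n\le1/2$, and the remaining part $\Gamma_1$.

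By \eqref{one}, $N(Dv)\cdot e_n\ge1/\sqrt2>1/2+1/5$. So \eqref{conv1} gives $\mathcal D\ge\omega(1/5)$ on $\Gamma_0$, and \eqref{cal2} yields
\begin{equation}\label{steep}
\Hd(\Gamma_0)\le cs\eps .
\end{equation}
Put $\varphi:=\phi_\tau*\one_V\in C^\infty_c(B'_{5/2})$. Taking $X=\varphi e_n$ in \eqref{GG}, we get $\int_\Gamma\varphi\,\nu_E\cdot e_n\dd\Hd=|V|$. Hence
\begin{equation}\label{overV}
\int_{\Gamma_1}\varphi\dd\Hd\le2|V|+2\Hd(\Gamma_0).
\end{equation}
Let $x\in\Gamma_1\cap C_1$ satisfy $\nu_E(x)\notin K_{m+5\delta}$. Then $\nu_E(x)=N(z)$ with $|z|<2$ and $|z|_\infty>m+5\delta$. For a.e. $y'\in B'_2\setminus V$ we have $|z-Dv(y')|\ge\delta$, so by \eqref{conv2} the bracket in \eqref{D} is at least $\bo(\delta)$. It follows that
\[
1\le\frac{\mathcal D(x)}{\bo(\delta)}+\varphi(x').
\]
We integrate over the set of such points $x$, and add $\Hd(\Gamma_0)$. Since $B_1\subset C_1$, estimates \eqref{V}, \eqref{cal2}, \eqref{steep} and \eqref{overV} give $\ex(0,1,m+5\delta)\le c\bo(\delta)^{-5}s\eps$. This is \eqref{decay}.

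\medskip\noindent
{\it Step 7: Iteration.} Given $L$, put $m:=\frac12\min\{m_*,L/d\}$. We show that there is $\eps\equiv\eps(n,\Lambda,\alpha,\omega,L)>0$ such that
\begin{equation}\label{point}
x\in\partial^*E,\ \ B_r(x)\Subset\Omega\ \text{ and \eqref{hyp}}\quad\Longrightarrow\quad\nu_E(x)\in K_{2m}.
\end{equation}
Apply Lemma \ref{gaps} with $a=\gamma/20$, $\chi=1+\alpha\gamma/(8d)$ and $\ell=m/5$. For $\eps\le\min\{\hat\eps,\bar\eps\}$ define
\[
\eps_j:=\eps^{\chi^j},\qquad m_j:=m+5\sum_{i<j}\delta_i\le2m,\qquad r_0:=r,\qquad r_{j+1}:=\eps_j^{\gamma/(4d)}\frac{r_j}{32}.
\]
We prove by induction that
\begin{equation}\label{ind}
\ex(x,r_j,m_j)\le\eps_j,\qquad\kappa r_j^\alpha\le\eps_j^2 .
\end{equation}
For $j=0$ this is \eqref{hyp}. Assume \eqref{ind} for some $j$. Then $\kappa r_{j+1}^\alpha\le\eps_j^{2+\alpha\gamma/(4d)}=\eps_{j+1}^2$. Moreover $\bo(\delta_j)^{-5}\le\eps_j^{-\gamma/4}$, so \eqref{decay} gives
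\[
\ex(x,r_{j+1},m_{j+1})\le\eps_j^{-\gamma/4}\,\ex(x,r_j/32,m_j+5\delta_j)\le c\,\eps_j^{1+\gamma/2}.
\]
We fix $\eps$ so that also $c\eps^{\gamma/4}\le1$. Since $\chi\le1+\gamma/4$, the last term is at most $\eps_{j+1}$, and \eqref{ind} follows.

In particular $\ex(x,r_j,2m)\to0$. By \eqref{dens}, the proportion of $\partial^*E\cap B_{r_j}(x)$ on which $\nu_E\notin K_{2m}$ tends to zero. The averages of $\nu_E$ over $\partial^*E\cap B_{r_j}(x)$ converge to $\nu_E(x)$, and $K_{2m}$ is a closed convex cone. This proves \eqref{point}.

\medskip\noindent
{\it Step 8: Conclusion.} Assume \eqref{flat} with $\eps_*\le\kappa_*$. We may take $x_0=0$, $r=1$ and $\nu=e_n$. Write $H:=H_{e_n}$ and $\Psi:=\Phi(0,\cdot)$, and pick $Z\in\partial\Psi(e_n)$. Choose $\rho\in(3/4,1)$ with $\Hd(\partial E\cap\partial B_\rho)=0$ and $\Hd((E\triangle H)\cap\partial B_\rho)\le c\eps_*$. By \eqref{paste} and \eqref{freeze}, and then by the divergence theorem in $E\cap B_\rho$ and in $H\cap B_\rho$,
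\[
P_\Psi(E,B_\rho)\le\int_{\partial H\cap B_\rho}Z\cdot e_n\dd\Hd+c\eps_*\le\int_{\partial^*E\cap B_\rho}Z\cdot\nu_E\dd\Hd+c\eps_* .
\]
Unit vectors outside $K_m$ have distance at least $m/2$ from $e_n$. Thus \eqref{conv1} yields
\[
\ex(x,1/4,m)\le\frac{c\eps_*}{\omega(m/2)}\qquad\text{for all }x\in B_{1/2}.
\]
If $\eps_*$ is small, \eqref{point} applies with radius $1/4$ at every point of $\partial^*E\cap B_{1/2}$. At these points $\nu_E=N(z)$ with $|z|\le2m\sqrt d\le L$. In particular $|\nu_E-e_n|\le L$.

It follows that $D_\xi\one_E\le0$ in $B_{1/2}$ for every $\xi$ with $\xi_n\ge L|\xi'|$. Every $x\in\partial E\cap B_{1/2}$ is a limit of density points of $E$, and also of its complement. So, within $B_{1/2}$, the cone $\{y_n-x_n<-L|y'-x'|\}$ lies in $E$ and the opposite cone lies outside $E$. Taking $x=0$, we see that each segment $\{y'\}\times(-1/4,1/4)$ with $|y'|<1/4$ meets $\partial E$. The cone property shows that the intersection is a single point, whose height is an $L$-Lipschitz function of $y'$, and that $E$ lies below it. \qed

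\subsection*{Proof of Theorem \ref{t2}} Here constants may also depend on $\Lambda'$ and on the number $\eps$ fixed in Step 1. The comparison of a set with its locally translated copies in Step 3 follows an idea of Savin \& Valdinoci \cite{SV}; see also \cite{CSV}.

\medskip\noindent
{\it Step 1: Flat points.} Let $x\in\partial E$ satisfy $\liminf_{r\to0}\fl(x,r)=0$. By Theorem \ref{t1}, $x\notin\Sigma$, and the oscillation of $\nu_E$ on $\partial^*E\cap B_r(x)$ tends to zero with $r$. So the averages of $\nu_E$ converge to a unit vector, $x\in\partial^*E$, and $\nu_E$ is continuous at $x$. Conversely, $\fl(x,r)\to0$ at every $x\in\partial^*E$, by De Giorgi's blow-up theorem. This proves the first two assertions. It also shows that $\partial E\setminus\partial^*E$ is a countable union of sets of the form
\[
S:=\{x\in\partial E:B_{2\eps}(x)\subset\Omega,\ \ \fl(x,r)\ge\eps\text{ for all }r\le\eps\}.
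\]
We fix $\eps>0$ and estimate $S$.

\medskip\noindent
{\it Step 2: Crossing translates are not minimizing.} Fix a dense sequence $\{y_j\}_{j\ge1}\subset B_1$. We claim that there is an integer $J\equiv J(n,\Lambda,\alpha,\omega,\eps)$ such that
\begin{equation}\label{cross}
\sum_{j=1}^J\dev_\Psi\big(E\cup(E+ty_j),B_t(x)\big)\ge\frac{t^d}J
\end{equation}
whenever $\Psi$ is a frozen integrand, $B_{2t}(x)$ is admissible, and $\fl(x,r)\ge\eps$ for all $r\le t$.

Suppose not, and take counterexamples $(E_J,\Psi_J)$, rescaled to $x=0$ and $t=1$. Along a subsequence, $E_J\to F$ in $L^1(B_2)$ and $\Psi_J$ converges to a frozen integrand $\Psi$. The set $F$ has finite perimeter in $B_2$, satisfies the volume bounds in \eqref{dens} at the origin, and has $\fl(0,r)\ge\eps$ for $r\le1$. By Lemma \ref{closure},
\[
\dev_\Psi(F\cup(F+y),B_1)=0
\]
for $y=y_j$. A second application of the lemma extends this to all $y\in B_1$.

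Let $x_1,x_2\in\partial^*F\cap B_{1/2}$ have normals $\nu_1,\nu_2$. Take $y=x_1-x_2$ and blow up at $x_1$. Lemma \ref{closure} shows that $W:=H_{\nu_1}\cup H_{\nu_2}$ minimizes $P_\Psi$ in every ball. Suppose $\nu_1\ne\pm\nu_2$. In the plane spanned by these vectors, consider the isosceles triangle
\[
T:=\{x:x\cdot\nu_1\ge0,\ x\cdot\nu_2\ge0,\ x\cdot(\nu_1+\nu_2)\le1\},
\]
and let $l$ be the length of its legs. The length of its base times the outer normal to the base equals $l(\nu_1+\nu_2)$. Adding the prism $T\times(-R,R)^{n-2}$ to $W$ therefore changes the energy by at most
\[
-l\,\omega(|\nu_1-\nu_2|)(2R)^{n-2}+O(R^{n-3}).
\]
This is negative for large $R$. We conclude that $\nu_1=\pm\nu_2$.

Thus, in $B_{1/2}$, the function $\one_F$ depends on a single coordinate and has locally finitely many jumps. By the volume bounds, one of them is at the origin. So $F$ is a half-space near $0$, which contradicts $\fl(0,r)\ge\eps$. This proves \eqref{cross}.

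\medskip\noindent
{\it Step 3: The cost of a localized translation.} Fix a small $t\in(0,1/8)$. Let $x_0\in S$, and let $r\le\eps$ satisfy $\kappa r^\alpha\le\min\{t^3,\kappa_*\}$. Rescale to $x_0=0$ and $r=1$, and put $\Psi:=\Phi(0,\cdot)$. Take $|y|\le t$ and $\eta\in C^\infty_c(B_{3/4})$ with $t|D\eta|\le1/4$. Let $E^\pm$ be the images of $E$ under the diffeomorphisms $x\mapsto x\pm\eta(x)y$. Their differentials are rank-one perturbations of the identity, so the change of variables formula gives
\[
P_\Psi(E^\pm,B_1)=\int_{\partial^*E\cap B_1}\Psi\big(\nu_E\pm[(y\cdot D\eta)\nu_E-(y\cdot\nu_E)D\eta]\big)\dd\Hd .
\]
We omit $B_1$ from the notation. By \eqref{smooth},
\[
P_\Psi(E^+)+P_\Psi(E^-)\le2P_\Psi(E)+cQ,\qquad Q:=\int_{\partial^*E}(t|D\eta|)^{1+\beta}\dd\Hd .
\]
Recall the submodularity inequality
\[
P_\Psi(E\cup E^+)+P_\Psi(E\cap E^+)\le P_\Psi(E)+P_\Psi(E^+).
\]
Let $I$ be the infimum of $P_\Psi$ among compact perturbations of $E$ in $B_1$. Both $P_\Psi(E^-)$ and $P_\Psi(E\cap E^+)$ are at least $I$, while $P_\Psi(E)\le I+ct^3$ by \eqref{freeze}. Consequently
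\begin{equation}\label{cost}
\dev_\Psi(E\cup E^+,B_1)=P_\Psi(E\cup E^+)-I\le3(P_\Psi(E)-I)+cQ\le ct^3+cQ .
\end{equation}
Note also that $E^+=E+y$ in $B_{\rho-t}$ if $\eta=1$ on $B_\rho$.

\medskip\noindent
{\it Step 4: Counting.} Choose $\eta=1$ on $B_{1/2}$ with $|D\eta|\le8$, so that $Q\le ct^{1+\beta}$. Let $x_1,\dots,x_M$ be a maximal family of points of the rescaled set $S$ in $B_{1/4}$, with mutual distances at least $2t$. The balls $B_t(x_i)\subset B_{1/2-t}$ are disjoint, and $\dev_\Psi$ is superadditive on disjoint balls. We sum \eqref{cross} over $i$ and use \eqref{cost} with $y=ty_1,\dots,ty_J$. This gives $M\le ct^{1+\beta-d}$.

In the original variables, for every sufficiently small $\rho$ and every $x_0\in S$, the set $S\cap B_\rho(x_0)$ is thus covered by $ct^{1+\beta-d}$ balls of radius $8t\rho$ centred in $S$. The constant $c$ does not depend on $t$. Iterating the covering, we find
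\[
\dim_{\mathcal H}S\le\frac{\log(ct^{1+\beta-d})}{\log(1/(8t))}.
\]
Letting $t\to0$ proves \eqref{dim}.

Finally, let $n=3$ and $\beta=1$, and suppose $S\neq\emptyset$. In Step 3 choose $\eta=1$ on $B_{2t}$, with $|D\eta(x)|\le c/(|x|\log(1/t))$. Summing \eqref{dens} over dyadic annuli gives $Q\le ct^2/\log(1/t)$. Then \eqref{cross} at the origin and \eqref{cost} yield
\[
t^2\le ct^3+\frac{ct^2}{\log(1/t)},
\]
which is false for small $t$. Hence $\partial E=\partial^*E$. By Step 1, $\partial E$ is locally a Lipschitz graph with continuous normal, so it is $C^1$. \qed

\subsection*{Proof of Theorem \ref{t3}} Slowly winding spirals are the familiar obstruction to the regularity of almost minimizers. We build a norm that is nearly polygonal at every angular resolution, and a curve that crosses one side of the relevant polygon each time the length scale is squared.

\medskip\noindent
{\it Step 1: The norm.} Put $r_0:=1/100$ and $r_{j+1}:=r_j^2$. Since \eqref{LL} fails, $\omega(0+)=0$. For $j\ge1$, let $\delta_j$ be the largest number of the form $2^{-k}\pi$, $k\ge3$, such that
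\begin{equation}\label{dj}
\omega(2\delta_j)\le r_{j+1}^2 .
\end{equation}
The sequence $\delta_j$ is nonincreasing and tends to zero, and $\delta_j\mathbb Z\subset\delta_{j+1}\mathbb Z$. For large $j$, maximality gives $\omega(4\delta_j)>r_0^{2^{j+2}}$. So the integrand in \eqref{LL} exceeds $c+j$ only on a set of measure at most $4\delta_j$. As the integral diverges, $\sum_j\delta_j=\infty$.

Write $\mathbf n(\vartheta):=(\cos\vartheta,\sin\vartheta)$. Let $\psi_l$ be the norm on $\R^2$ whose unit ball is the regular polygon with vertices $\mathbf n(\vartheta)$, $\vartheta\in\delta_l\mathbb Z$. Define
\[
\Phi_l(\xi):=\big(\psi_l(\xi_1,\xi_2)^2+\xi_3^2+\dots+\xi_n^2\big)^{1/2},\qquad\Phi:=8r_1^{-2}\sum_{l\ge1}r_l^2\,\Phi_l .
\]
We have $|\xi|\le\Phi_l(\xi)\le(1+\delta_l^2/4)|\xi|$. Let $\nu_1,\nu_2$ be unit vectors at distance $t>0$, and let $l$ be the first index with $2\delta_l\le t$. Then
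\[
\Phi_l(\nu_1)+\Phi_l(\nu_2)-\Phi_l(\nu_1+\nu_2)\ge2-|\nu_1+\nu_2|-\frac{\delta_l^2}2\ge\frac{t^2}8 .
\]
Moreover $r_1^{-2}r_l^2\ge\omega(t)$. For $l=1$ this holds because $\omega\le1$, and for $l>1$ it follows from \eqref{dj} with $j=l-1$. So $\Phi$ is a norm satisfying \eqref{ass} with modulus $t^2\omega(t)$.

\medskip\noindent
{\it Step 2: The curve.} Enumerate the rationals. We choose centres $c_k$, indices $1=j_1<j_2<\dots$, and intervals $U_k:=[c_k-r_{j_k},c_k+r_{j_k}]$ by induction. Let $c_k$ be the first rational outside $\bigcup_{i<k}U_i$. For $k\ge2$, then take $j_k$ so large that
\[
\sum_{j_{k-1}\le j<j_k}\delta_j\ge2\pi,\qquad r_{j_k-1}\le\operatorname{dist}\Big(c_k,\bigcup_{i<k}U_i\Big).
\]
The intervals $U_k$ are disjoint and cover $\mathbb Q$. Let $\varphi\colon\R\to[0,1]$ be the $2$-Lipschitz function equal to $1$ on $[-1/2,1/2]$ and to $0$ outside $(-1,1)$. For $j_k\le j<j_{k+1}$, set $t_j:=c_k$ and $\varphi_j(t):=\varphi((t-t_j)/r_j)$. Define
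\[
\theta_j:=\sum_{1\le i\le j}\delta_i\varphi_i,\qquad\theta:=\sum_{i\ge1}\delta_i\varphi_i,\qquad\zeta(t):=\int_0^t\mathbf n\big(\theta(s)+\tfrac\pi2\big)\dd s .
\]
By construction, $\theta_{i-1}$ is constant on $\{|t-t_i|\le r_{i-1}/2\}$, with value in $\delta_i\mathbb Z$.

Let $I$ be an interval with $r_{j+1}/4\le|I|<r_j/4$ for some $j\ge0$. Then
\begin{equation}\label{ex1}
|\{\theta\ne\theta_{j+1}\}|\le4r_{j+2}\le64|I|^2 .
\end{equation}
Furthermore, there are $i\in\{1,\dots,j+1\}$ and $\vartheta\in\delta_i\mathbb Z$ such that
\begin{equation}\label{ex2}
\theta_{j+1}=\vartheta+\delta_i\varphi_i\qquad\text{on }I .
\end{equation}
To see this, let $i\le j+1$ be the largest index for which $\varphi_i$ does not vanish identically on $I$. If there is none, \eqref{ex2} is trivial. Otherwise every $t\in I$ satisfies $|t-t_i|\le r_i+r_j/4\le r_{i-1}/2$, so $\theta_{i-1}$ is constant on $I$.

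By \eqref{ex1} and \eqref{ex2}, the function $\theta$ stays within $\pi/8$ of a constant on $I$, except on a set of measure at most $16r_0|I|$. The same holds if $|I|\ge r_0/4$, because $|\{\theta\ne0\}|\le4r_1$. Since $(1-16r_0)\cos(\pi/8)-16r_0>1/2$, we obtain
\begin{equation}\label{chord}
|\zeta(t)-\zeta(s)|\ge|t-s|/2\qquad\text{for all }s,t\in\R .
\end{equation}
Thus $\zeta$ is a bi-Lipschitz line. The region $E_0\subset\R^2$ on its left has locally finite perimeter, with outer normal $\mathbf n(\theta(t))$ at $\zeta(t)$ for a.e. $t$. We set $E:=E_0\times\R^{n-2}$.

\medskip\noindent
{\it Step 3: Almost minimality.} We claim that for each $l\ge1$ and each bounded interval $I$ there is $Z_l\in\R^2$ with $Z_l\cdot\xi\le\psi_l(\xi)$ for all $\xi$, such that
\begin{equation}\label{ex3}
\int_I\big[\psi_l(\mathbf n(\theta))-Z_l\cdot\mathbf n(\theta)\big]\dd t\le\frac{c|I|^2}{r_l}.
\end{equation}
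For any such $Z_l$ the bracket is a $4$-Lipschitz function of $\theta$ with values in $[0,4]$. If $|I|\ge r_l/4$, take $Z_l=0$. Otherwise, by \eqref{ex1}, it suffices to prove \eqref{ex3} with $\theta$ replaced by the function in \eqref{ex2}. If $i\ge l$, its values lie between two consecutive points of $\delta_l\mathbb Z$. The norm $\psi_l$ is linear on the corresponding sector, so we can make the bracket vanish. If $i<l$, its oscillation on $I$ is at most $2\delta_i|I|/r_i\le|I|/r_l$. In this case we take $Z_l\in\partial\psi_l(\mathbf n(\theta_{j+1}(t_*)))$ for some $t_*\in I$. This proves the claim.

Let $B\subset\R^n$ be a ball of radius $r$. By \eqref{chord}, $\partial E\cap B\subset\zeta(I)\times\R^{n-2}$ for an interval $I$ of length at most $4r$. The constant vector $Z:=8r_1^{-2}\sum_lr_l^2(Z_l,0)$ satisfies $Z\cdot\xi\le\Phi(\xi)$ for all $\xi\in\R^n$. If $E\triangle F\Subset B$, then $Z$ has the same flux through $\partial^*E\cap B$ and $\partial^*F\cap B$. Hence
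\[
\mathcal P(E,B)-\mathcal P(F,B)\le\int_{\partial^*E\cap B}[\Phi(\nu_E)-Z\cdot\nu_E]\dd\Hd\le cr^{n-2}|I|^2\sum_{l\ge1}r_l\le cr^n .
\]
So $E$ is an almost minimizer with $\alpha=1$.

\medskip\noindent
{\it Step 4: The singular set.} The set $T:=\R\setminus\bigcup_kU_k$ has positive measure. Since the closed intervals $U_k$ cover $\mathbb Q$ and $|U_k|\to0$, every neighbourhood of a point of $T$ contains some $U_k$. On $U_k$ the function $\theta$ is continuous and takes all values in $[0,2\pi]$. Thus the normals of $E$ along $\zeta(U_k)$ fill a great circle. The normals of a Lipschitz subgraph, on the other hand, lie in a compact subset of an open hemisphere. Therefore $\zeta(T)\times\R^{n-2}\subset\Sigma$, and $\mathcal H^{n-1}(\Sigma)>0$ by \eqref{chord}. \qed

\begin{rem}\label{cone}
For $n\ge5$, Theorem \ref{t1} fails with a $C^1$ conclusion, even for exact minimizers and $\omega(t)=t^2/4$. Mooney \cite{Moo} constructs a uniformly convex $F$ on $\R^4$ for which $\int F(Dv)\dd x'$ has a Lipschitz, one-homogeneous, nonlinear minimizer $v$. Adding the squares of further variables gives such an example in $\R^d$ for $d\ge4$. Normalize $F$ so that $F(z)-|z|^2/2$ is convex, nonnegative and zero at the origin. For $\eps\in(0,1)$, the function
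\[
G(z):=\eps^2F(z/\eps)+1-\sqrt{1+|z|^2}
\]
has the same three properties. Put $M:=1+\|Dv\|_{L^\infty}$ and
\[
\Phi(\xi):=|\xi|+\sup\big\{(-\sigma,G(z)-\sigma\cdot z)\cdot\xi:\ |z|\le\eps M,\ \sigma\in\partial G(z)\big\}.
\]
Then \eqref{ass} holds with $\kappa=0$, $\omega(t)=t^2/4$, and $\Lambda$ independent of $\eps$. Moreover $\Phi(-z,1)=1+\eps^2F(z/\eps)$ for $|z|\le\eps M$. So the field obtained from the flux of $\eps v$ through \eqref{lift} calibrates the subgraph of $\eps v$. This subgraph is a minimizing cone that is not a half-space, yet it satisfies \eqref{flat} once $\eps$ is small.
\end{rem}

\end{document}
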